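\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\uf}{\underline{f}}
\newcommand{\sym}{\mathbf{f}^{\alpha}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem.}[section]
\newtheorem{remark}[theorem]{Remark.}
\newtheorem{lemma}[theorem]{Lemma.}
\newtheorem{proposition}[theorem]{Proposition.}
\newtheorem{corollary}[theorem]{Corollary.}
\newenvironment{proof}{{\em Proof:\ }}{\hfill\rule{2mm}{2mm}\par\vspace{2ex}}

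\begin{document}

\title{Failure of Bernstein's finiteness theorem for formal power series in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a perfect field $k$ of characteristic $p>0$, we prove that the $\cD$-modules
$$A_{f_1\cdots f_r}\,f_1^{\alpha_1}\cdots f_r^{\alpha_r},\qquad f_i\in A=k[[X_1,\dots,X_n]],\quad \alpha_i\in\Z_p,$$
all have finite length if and only if $n\leq 3$. In four variables, two series suffice to produce one which is not finitely generated. Hence holonomicity cannot be extended from polynomials to formal power series with its usual stability properties. We also prove that $F$-jumping numbers can accumulate, both for a real divisor on $k[[X_1,X_2,X_3]]$ and for a principal ideal on a normal variety of dimension four.
\end{abstract}

\section*{Introduction}

Fern\'andez-Lebr\'on and Narv\'aez-Macarro \cite{FN} showed that $A\otimes_k k(t)_{per}$ is noetherian for $A=k[[X_1,\dots,X_n]]$, as a step towards a version of \cite{Nar} in characteristic $p$. In characteristic zero, the extension $k\to k(t)$ studied in \cite{Nar} adjoins the exponent of $f^t$. It is used to carry Bernstein's theory \cite{Ber} from polynomials to formal and $p$-adic series \cite{Bj,MN}. The basic result of that theory is that the modules
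$$M(\uf,\alpha)=A_{f_1\cdots f_r}\,f_1^{\alpha_1}\cdots f_r^{\alpha_r}$$
have finite length over the ring $\cD$ of differential operators. We ask here whether this result holds for formal power series in characteristic $p$, where the exponents are $p$-adic integers.

All the known cases point to a positive answer. Over polynomial rings, finite length follows from the theory of holonomic modules of Bavula and Lyubeznik \cite{Bav,Ly2} (see also B\o gvad \cite{Bog}). For rational exponents it follows from Lyubeznik's theory of $F$-modules \cite{Ly1}. For $r=1$, finite generation is part of the Bernstein--Sato theory of \cite{Mus,Bit,JNQ}, which Takeuchi \cite{Take} has recently extended to other coefficients.

We prove that the answer is positive exactly when $n\leq 3$ (see theorem \ref{main}). For $n\geq 4$ the module $M(\uf,\alpha)$ need not even be finitely generated. In particular, a class of finitely generated modules over formal power series rings cannot both contain the modules $X_1^{\alpha_1}X_2^{\alpha_2}$ and be stable under inverse images. Nor can it contain the algebraic holonomic modules and be stable under localization (corollary \ref{noclass}).

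The case $r=1$ rests on the discreteness of $F$-jumping numbers \cite{BMS1,BMS2}, and in the last section we find the limits of that property. P\'erez \cite{Per} showed that only finitely many mixed test ideals occur in a bounded region, for regular rings essentially of finite type over a finite field. Our construction shows that this fails in $\F_p[[X_1,X_2,X_3]]$, where the jumping numbers of a real divisor can accumulate (theorem \ref{real}). On normal varieties, discreteness is known under $\Q$-Gorenstein hypotheses and some weakenings of them \cite{BSTZ,GS}. To our knowledge the general case was open, as was the corresponding question of de Fernex and Hacon \cite{dFH} in characteristic zero. A second construction answers both negatively (theorem \ref{normal} and corollary \ref{zero}). In both constructions, an order of vanishing which appears at the $e$-th iterate of Frobenius grows faster than $p^e$.

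\section{Preliminaries and notations}

Unless otherwise stated, $k$ is a perfect field of characteristic $p>0$, and $A=k[[X_1,\dots,X_n]]$ has maximal ideal $\fm$. The letters $q,Q$, with or without indices, stand for powers of $p$. The field of fractions of a domain $B$ is written $Qt(B)$.

The ring of $k$-linear differential operators of $A$ is $\cD=\bigcup_q\cD_q$, where $\cD_q=\End_{A^q}(A)$. The ring $\cD_q$ is generated by $A$ and the divided powers $\partial_j^{[i]}$, $i<q$, of the partial derivatives. Every localization of $A$ is a $\cD$-module, on which $\cD_q$ commutes with multiplication by $q$-th powers.

For an ideal $\fa$, we write $\fa^{[q]}$ for the ideal generated by the $q$-th powers of its elements, and $I_q(\fa)$ for the smallest ideal $I$ such that $\fa\subset I^{[q]}$. The freeness of $A$ over $A^q$ has the following standard consequences (cf. \cite{ABL,BMS1}):
\begin{enumerate}
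\item The extension of scalars $F_q^*$ by $a\mapsto a^q$ is exact and faithful. In particular $F_q^*(\fa/\fb)=\fa^{[q]}/\fb^{[q]}$, and $a^q\in\fa^{[q]}$ implies $a\in\fa$.
\item $\cD_q\fa=I_q(\fa)^{[q]}$. Thus the $\cD_q$-stable ideals are those of the form $I^{[q]}$.
\item $I_q(\fb^{[q]}\fa)=\fb I_q(\fa)$ and $I_{qq'}(a^{q'})=I_q(a)$.
\end{enumerate}

Let $\uf=(f_1,\dots,f_r)$ be non zero elements of $A$, $f=f_1\cdots f_r$ and $\alpha\in\Z_p^r$. For $\nu\in\Z^r$ we put $\uf^{\nu}=\prod f_i^{\nu_i}$. The $\cD$-module $M(\uf,\alpha)$ is the free $A_f$-module on a symbol $\sym$, on which $P\in\cD_q$ acts by
$$P(a\,\sym)=\uf^{-\nu}P(a\uf^{\nu})\,\sym,\qquad \nu\in\Z^r,\quad \nu\equiv\alpha \pmod q.$$
The result depends neither on $\nu$ nor on $q$. For example, $\partial^{[i]}X^{\alpha}=\binom{\alpha}{i}X^{\alpha-i}$.

We call an element $\theta$ of a $\cD$-module {\em $q$-horizontal} if $P(a\theta)=P(a)\theta$ for all $P\in\cD_q$ and $a\in A$. If $\nu\equiv\alpha\pmod q$, then $\uf^{-\nu}\sym$ is $q$-horizontal.

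\begin{remark}\label{reduce}
Up to isomorphism of $M(\uf,\alpha)$, we may suppose that the $f_i$ are irreducible and pairwise non associated, and that $\alpha_i=0$ whenever $\alpha_i\in\Z$. Indeed, we can factor the $f_i$ and collect the exponents. Constant factors play no role, and for $\varepsilon\in 1+\fm$ the power $\varepsilon^{\alpha_i}$ converges to a unit of $A$.
\end{remark}

\begin{lemma}\label{socle}
A $\cD$-module which is $\fm$-torsion is generated by its socle, i.e. by the elements killed by $\fm$.
\end{lemma}
\begin{proof}
If $\theta$ is killed by $\fm^{[q]}$, then $\cD_q\theta$ is a module over the matrix algebra $\cD_q/(X_1^q,\dots,X_n^q)=\End_k(A/\fm^{[q]})$. It is therefore a direct sum of copies of the simple module $A/\fm^{[q]}$, and each copy is generated by its socle.
\end{proof}

The {\em test ideal} $\tau(\Delta)$ of an effective real divisor $\Delta$ on $\Spec(A)$ is the common value, for $q\gg0$, of the ideals $I_q(a_q)$, where $a_q$ is an equation of $\lceil q\Delta\rceil$ (cf. \cite{BMS1}). It decreases when $\Delta$ increases. The {\em mixed test ideals} of $\uf$ are the ideals $\tau(\uf^{\sigma})=\tau(\sum\sigma_i\dv f_i)$ for $\sigma\in\mathbb{R}_{\geq0}^r$. By property 3, we have $\tau(\uf^{\nu/q})=I_q(\uf^{\nu})$ for $\nu\in\N^r$. The {\em jumping numbers} of a decreasing family of ideals, such as $t\mapsto\tau(t\Delta)$, are the points where it is not locally constant.

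\section{Hypersurfaces with a small singular locus}

In this section $\uf$ and $\alpha$ are as in remark \ref{reduce}, $M=M(\uf,\alpha)$ and $J=(f,\partial_1f,\dots,\partial_nf)$. We shall bound the length of $M$ when $\dim(A/J)\leq1$ (prop. \ref{small}). This gives one half of theorem \ref{main}.

\begin{lemma}\label{jac}
We have $\dim(A/J)\leq n-2$, and $J\subset I_q(f^{q-1})$ for all $q$.
\end{lemma}
\begin{proof}
If $J$ were contained in a prime of height one, some $f_i$ would divide all its partial derivatives. The ideal $(f_i)$ would be $\cD_p$-stable, so $(f_i)=I^{[p]}$. Then $I\subset(f_i)$ and $f_i\in(f_i^p)$, which is absurd.

Let $\partial=\partial_j$. Over the Witt vectors of $k$, the relation $\partial^{[q-1]}\partial=q\,\partial^{[q]}$ gives $\partial^{[q-1]}(f^{q-1}\partial f)=\partial^{[q]}(f^q)$ for every series $f$. This identity then holds over $k$, where its right hand side is $(\partial f)^q$. Hence $f^q$ and $(\partial f)^q$ belong to $\cD_qf^{q-1}=I_q(f^{q-1})^{[q]}$.
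\end{proof}

Let $\nu(q)\in\{0,\dots,q-1\}^r$ be congruent to $\alpha$ modulo $q$, and put $\theta_q=\uf^{-\nu(q)}\sym$. If $\alpha_i\neq0$, then $\alpha_i\notin\Z$, so both $\nu_i(q)$ and $q-\nu_i(q)$ tend to infinity with $q$.

For a non zero $\cD$-submodule $N\subset M$, let $S(N)$ be the set of indices $i$ such that $\alpha_i=0$ and $N$ contains an element $a\,\sym$ where $a$ has a pole along $f_i$. Let $g=\prod_{i\in S(N)}f_i$. The element $g^{-q}\theta_q$ is $q$-horizontal, so there is a unique ideal $L_q(N)$ such that
$$N\cap Ag^{-q}\theta_q=L_q(N)^{[q]}\,g^{-q}\theta_q .$$
Each element of $N$ lies in this intersection for $q\gg0$.

\begin{lemma}\label{lower}
For $q\gg0$ we have $J^2\subset L_q(N)$.
\end{lemma}
\begin{proof}
We first show that $g^{-1}\sym\in N_{\fp}$ for every prime $\fp\not\supset J$.

Suppose that $f\in\fp$. Then $f\notin\fp^2A_{\fp}$, so exactly one $f_i$ lies in $\fp$, and it is a regular parameter of $A_{\fp}$. Choose $\theta=af_i^b\,\sym\in N$ with $a\in A$ not divisible by $f_i$, and with $b<0$ if $i\in S(N)$. Write $b+\nu_i(q)=qc+b'$ with $0\leq b'<q$. For $q\gg0$ we have $c=-1$ if $i\in S(N)$, and $c=0$ otherwise. Moreover
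$$\theta=a'f_i^{b'}\cdot f_i^{qc}\theta_q,\qquad a'=a\prod_{j\neq i}f_j^{\nu_j(q)} .$$
By Krull's theorem, $a\notin f_iA_{\fp}+\fp^{[q]}A_{\fp}=(\fp^{[q]}A_{\fp}:f_i^{q-1})$ for $q\gg0$. Hence $I_q(a'f_i^{b'})\not\subset\fp$. Since $f_i^{qc}\theta_q$ is $q$-horizontal, it belongs to $(\cD_q\theta)_{\fp}\subset N_{\fp}$. So does $g^{-1}\sym$, which is a multiple of it over $A_{\fp}$. When $f\notin\fp$, the same argument applies with the powers of $f_i$ omitted.

It follows that a power of $J$ sends $g^{-1}\sym$ into $N$. Now $g^{-1}\sym=g^{q-1}\uf^{\nu(q)}\cdot g^{-q}\theta_q$, and $g^{q-1}\uf^{\nu(q)}$ divides $f^{q-1}$. For $q\gg0$, lemma \ref{jac} gives
$$L_q(N)\supset I_q(J^{[q]}f^{q-1})=J\,I_q(f^{q-1})\supset J^2 .$$
\end{proof}

\begin{proposition}\label{small}
If $\dim(A/J)\leq1$, then the length of $M(\uf,\alpha)$ is finite and bounded independently of $\alpha$.
\end{proposition}
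\begin{proof}
Let $\lambda$ be the sum of the lengths of the localizations of $A/J^2$ at its non maximal primes. As in any noetherian local ring of dimension at most one, there is an integer $\mu$ such that every ideal of $A/J^2$ is generated by $\mu$ elements.

Consider a chain $N_0\subsetneq\dots\subsetneq N_l$ of non zero submodules of $M$ with the same set $S(N_i)$. Take $q\gg0$ and put $L_i=L_q(N_i)$, so that $J^2\subset L_0\subset\dots\subset L_l$. For $i<j$, the module $F_q^*(L_j/L_i)$ is identified with an $A$-submodule of $N_j/N_i$. If $q$ is large enough, this submodule contains any finite subset given in advance.

If $N_{i+1}/N_i$ is not $\fm$-torsion, then neither is $L_{i+1}/L_i$ for $q\gg0$. Thus this happens for at most $\lambda$ indices $i$.

If $N_j/N_i$ is $\fm$-torsion, its socle has dimension at least $j-i$, by lemma \ref{socle} applied to the intermediate submodules. The same is then true of $F_q^*(L_j/L_i)$ for $q\gg0$. For a finitely generated module $T$, flatness gives
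$$\Hom_A(A/\fm^{[q]},F_q^*T)=F_q^*\Hom_A(k,T).$$
Since the socle of $A/\fm^{[q]}$ has dimension one, the socles of $T$ and $F_q^*T$ have the same dimension. The socle of $L_j/L_i$ is a quotient of an ideal of $A/J^2$, so $j-i\leq\mu$.

Therefore $l+1\leq(\lambda+1)(\mu+1)$. Along an arbitrary chain, $S(N)$ increases and takes at most $r+1$ values. The length of $M$ is thus at most $(r+1)(\lambda+1)(\mu+1)$.
\end{proof}

\section{Two binary forms over a formal power series ring}\label{forms}

In this section $n\geq4$, and we write
$$A=B[[u,v]],\qquad B=k[[x,y,X_5,\dots,X_n]],\qquad K=Qt(B).$$
We shall construct two forms in $u,v$ with coefficients in $\F_p[[x,y]]$. The only property of them needed later is stated in prop. \ref{key}.

The idea is to hide an infinite sequence of elements $\delta_i$ in a single series $h$ of Liouville type. Each $\delta_i$ is recovered from $h$ by a product of Frobenius twists of matrices taken from a finite set. The description of a sequence by matrix products indexed by digits is borrowed from the theory of automata (cf. \cite{AS}). The passage between forms and matrices is the one used to compute Hasse--Witt matrices.

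We fix the following constants, which we have not tried to make small:
$$m=10^{49},\qquad d=7(m^2+1),\qquad q\geq d,\qquad Q=q^{m+1}.$$
For $i\geq0$ we define
$$Q_i=Q^{3^i},\qquad n_i=\frac{Q_i-1}{Q-1},\qquad G_i=x^{n_i}-y^{n_i},\qquad F_i=G_i^{Q_i}.$$
Since $n_i$ is prime to $p$, the element $G_i$ has no multiple factor in $B$. Since $n_i$ divides $n_{i+1}$, the element $G_i$ divides $G_{i+1}$. It follows that $\rho_i=F_{i+1}^{Q_{i+1}}/F_i^{Q_i+1}$ is a polynomial without constant term. We may thus define in $\F_p[[x,y]]$
$$\varepsilon_i=1+\rho_i+\rho_i\rho_{i+1}+\cdots,\qquad h_i=\varepsilon_iF_i^{Q_i},\qquad \delta_i=h_i-F_i^{Q_i},\qquad h=h_0.$$
From $\varepsilon_i=1+\rho_i\varepsilon_{i+1}$ we obtain
\begin{equation}\label{delta}
F_i\,\delta_i=h_{i+1}=\varepsilon_{i+1}F_{i+1}^{Q_{i+1}} .
\end{equation}

For a matrix $C$, let $C^{[Q]}$ be the matrix obtained by raising each entry to the power $Q$. The {\em $Q$-product} of a sequence $C_0,\dots,C_{l-1}$ of square matrices is
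$$C_0\,C_1^{[Q]}\cdots C_{l-1}^{[Q^{l-1}]} .$$
We define $q$-products in the same way. Let $E_{ij}$ denote the matrix units. Let $\Sigma$ be the set of $7\times7$ matrices with entries in $\{0,\pm1,\pm x,\pm y,\pm xy,h\}$. It has at most $m$ elements.

\begin{lemma}\label{seven}
For every $i\geq0$, the matrix $\delta_iE_{11}$ is the $Q$-product of a sequence of $3^{i+1}$ elements of $\Sigma$.
\end{lemma}
\begin{proof}
We regard $2\times2$ matrices as $7\times7$ matrices by adding zeros. Let
$$U_j=\begin{pmatrix}G_j&0\\-G_j^{Q_j+1}&1\end{pmatrix},\qquad V_j=\begin{pmatrix}1&0\\-G_j^{Q_j}&0\end{pmatrix}.$$
By (\ref{delta}) we have $(h_j,1)U_j^{[Q_j]}=(h_{j+1},1)$ and $(h_j,1)V_j^{[Q_j]}=(\delta_j,0)$. Hence
$$\delta_iE_{11}=\begin{pmatrix}h&1\\0&0\end{pmatrix}U_0^{[Q_0]}\cdots U_{i-1}^{[Q_{i-1}]}\,V_i^{[Q_i]} .$$
Since $1+2+2\cdot3+\dots+2\cdot3^{j-1}=3^j$, it is enough to write $U_j$ and $V_j$ as $Q$-products of $2\cdot3^j$ elements of $\Sigma$.

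The polynomials $G_j$ and $G_j^{Q_j}$ have two terms, and their product has four. So each of $U_j$, $V_j$ has the form $\sum_{l=1}^7c_l\,x^{a_l}y^{b_l}E_{i_lj_l}$, with $c_l\in\{0,\pm1\}$ and
$$a_l,b_l\in\{0,\ n_j,\ n_jQ_j,\ n_j(Q_j+1)\}.$$
In base $Q$, these exponents have at most $2\cdot3^j$ digits, all equal to $0$ or $1$. The diagonal matrix with entries $x^{a_l}y^{b_l}$ is therefore the $Q$-product of $2\cdot3^j$ diagonal matrices with entries in $\{1,x,y,xy\}$. We multiply the first of them on the left by $\sum c_lE_{i_ll}$, and the last on the right by $\sum E_{lj_l}$. The resulting matrices lie in $\Sigma$ and have the required $Q$-product.
\end{proof}

\begin{lemma}\label{two}
There are two $d\times d$ matrices $T_1,T_2$ over $\F_p[x,y,h]$ with the following property. For every $i\geq0$, some sequence of length $(m+1)3^{i+1}$ in $T_1,T_2$, containing both of them, has a $q$-product whose first column is $(\delta_i,0,\dots,0)$.
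\end{lemma}
\begin{proof}
List $\Sigma$ as $C_1,\dots,C_m$, with repetitions if necessary. We use blocks of size $7\times7$, indexed by a symbol $*$, which comes first, and by the pairs $(a,j)$ with $1\leq a,j\leq m$. We agree that $(a,m+1)=*$. The blocks are as follows:
\begin{itemize}
\item Both $T_1$ and $T_2$ have the block $C_a$ in position $(*,(a,1))$.
\item $T_1$ has the identity in position $((a,j),(a,j+1))$ when $j\neq a$, and $T_2$ has the identity in that position when $j=a$.
\item All other blocks are zero.
\end{itemize}
The {\em code} of $C_a$ is the sequence, with places numbered $0,\dots,m$, which has $T_2$ in place $a$ and $T_1$ elsewhere. Let us compute the block column $*$ of its $q$-product. The only paths of $m+1$ steps ending at $*$ are $*,(a',1),\dots,(a',m),*$, and such a path contributes only if $a'=a$. So this $q$-product preserves the column vectors supported in the block $*$, and it acts on them as $C_a$.

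Since $Q=q^{m+1}$, it remains to replace each matrix in lemma \ref{seven} by its code.
\end{proof}

Consider the local cohomology module
$$H=K\otimes_B\bigl(A_{uv}/(A_u+A_v)\bigr)=\bigoplus_{i,j\geq1}K\,u^{-i}v^{-j}.$$
It is the quotient of a localization of $A$ by a sum of two others, so it is a $\cD$-module. For every $q'$, the $q'$-th power map induces an additive map $\eta\mapsto\eta^{[q']}$ on $H$, and $\eta^{[q']}$ is $q'$-horizontal. We put $\xi=u^{-1}v^{-d}\in H$.

\begin{proposition}\label{key}
There are non zero elements $f_1,f_2\in\F_p[x,y,h][u,v]$, homogeneous of positive degree in $u,v$, and pairs $\mu_i\in\{1,\dots,Q_{i+1}-1\}^2$ such that
$$\uf^{\mu_i}\,\xi^{[Q_{i+1}]}=\delta_i\,\xi\qquad\mbox{for all }i\geq0 .$$
\end{proposition}
\begin{proof}
Let $\xi_i=u^{-i}v^{-(d+1-i)}$ for $1\leq i\leq d$, so that $\xi=\xi_1$. For $b=1,2$ we define
$$f_b=\sum_{i,j=1}^d(T_b)_{ij}\,u^{qj-i}\,v^{q(d+1-j)-(d+1-i)} .$$
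The exponents are non negative because $q\geq d$. The monomial of index $(i,j)$ multiplies $\xi_l^{[q]}$ into $u^{q(j-l)-i}v^{q(l-j)-(d+1-i)}$. This is $\xi_i$ if $j=l$. Otherwise one of the two exponents is non negative, and the product is zero in $H$. Hence
$$f_b\,\xi_l^{[q]}=\sum_i(T_b)_{il}\,\xi_i .$$
Let $T$ be the $q$-product of $T_{b_0},\dots,T_{b_{e-1}}$. By induction on $e$ we find
$$f_{b_0}f_{b_1}^{q}\cdots f_{b_{e-1}}^{q^{e-1}}\;\xi_l^{[q^e]}=\sum_iT_{il}\,\xi_i .$$
We apply this with $l=1$ to the $i$-th sequence of lemma \ref{two}, for which $q^e=Q_{i+1}$. Both $f_1$ and $f_2$ occur in the product, and they are non zero because $\delta_i\neq0$.
\end{proof}

\section{Finite length of $M(\uf,\alpha)$}

We keep the notations of section \ref{forms}, and we put $q_0=1$ and $q_i=Q_1\cdots Q_i$.

\begin{proposition}\label{notfg}
Let $\uf=(f_1,f_2)$ and $\mu_i$ be as in proposition \ref{key}, and let $\alpha=\sum_{i\geq0}q_i\mu_i\in\Z_p^2$. Then the $\cD$-module $M=M(\uf,\alpha)$ is not finitely generated.
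\end{proposition}
\begin{proof}
Let $\nu_i=\sum_{j<i}q_j\mu_j$ and $\theta_i=\uf^{-\nu_i}\sym$. Since $\nu_i\equiv\alpha\pmod{q_i}$, the element $\theta_i$ is $q_i$-horizontal. Both coordinates of $\nu_i$ tend to infinity, so $M$ is the increasing union of the free modules $A\theta_i$, with
$$\theta_i=\uf^{q_i\mu_i}\,\theta_{i+1}.$$

The infinite product $\gamma_i=\prod_{j\geq i}\varepsilon_{j+1}^{\,q_j/q_i}$ converges to a unit of $B$, and $\gamma_i=\varepsilon_{i+1}\gamma_{i+1}^{Q_{i+1}}$. By (\ref{delta}), the elements $c_i=\gamma_i/F_i$ of $K$ satisfy $c_i=\delta_i\,c_{i+1}^{Q_{i+1}}$. Proposition \ref{key} then gives
$$c_i\xi=\uf^{\mu_i}(c_{i+1}\xi)^{[Q_{i+1}]} .$$
Thus the elements $\eta_i=(c_i\xi)^{[q_i]}$ of $H$ satisfy $\eta_i=\uf^{q_i\mu_i}\eta_{i+1}$, and there is an $A$-linear map $\pi:M\to H$ with $\pi(\theta_i)=\eta_i$. Since $\theta_i$ and $\eta_i$ are both $q_i$-horizontal, $\pi$ commutes with $\cD_{q_i}$ on $A\theta_i$. Hence $\pi$ is $\cD$-linear.

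For non zero $b\in B$, the elements of $H$ with coefficients in $B_b$ form a $\cD$-submodule, namely the image of $A_{buv}$. The module $H$ is the directed union of these submodules. If $M$ were finitely generated, one of them would contain $\pi(M)$, and we would have $c_i^{q_i}\in B_b$ for all $i$. Every irreducible factor of $G_i$ would then divide $b$, and so would $G_i$ itself. This is impossible, because the order $n_i$ of $G_i$ tends to infinity.
\end{proof}

\begin{theorem}\label{main}
For a perfect field $k$ of characteristic $p>0$ and $A=k[[X_1,\dots,X_n]]$, the three conditions below are equivalent:
\begin{enumerate}
\item[(a)] $n\leq3$.
\item[(b)] For all non zero $f_1,\dots,f_r\in A$, the length of the $\cD$-module $M(\uf,\alpha)$ is finite and bounded independently of $\alpha\in\Z_p^r$.
\item[(c)] For all non zero $f_1,f_2\in A$ and all $\alpha\in\Z_p^2$, the $\cD$-module $M(\uf,\alpha)$ is finitely generated.
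\end{enumerate}
\end{theorem}
\begin{proof}
For (a) $\Rightarrow$ (b), we make the reduction of remark \ref{reduce}. Lemma \ref{jac} gives $\dim(A/J)\leq1$, and proposition \ref{small} applies. The implication (b) $\Rightarrow$ (c) is clear, and (c) $\Rightarrow$ (a) is proposition \ref{notfg}.
\end{proof}

Recall from \cite{Bav,Ly2} that a $\cD$-module over $k[X_1,\dots,X_n]$ is {\em holonomic} if it has an exhaustive filtration by vector spaces of dimension $O(i^n)$ which is compatible with the Bernstein filtration. Such a module has finite length.

\begin{corollary}\label{noclass}
For each $n$, let $\cH_n$ be a class of finitely generated $\cD$-modules over $k[[X_1,\dots,X_n]]$. Then none of the following statements can hold:
\begin{enumerate}
\item $\cH_2$ contains all the modules $M((X_1,X_2),\alpha)$, and the classes $\cH_n$ are stable under inverse image by local $k$-homomorphisms.
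\item $\cH_4$ contains all the modules $M(f,\alpha)$ with $r=1$, and it is stable under tensor product.
\item $\cH_5$ contains the scalar extensions of the holonomic modules over the polynomial ring, and it is stable under localization at series of order one.
\end{enumerate}
\end{corollary}
\begin{proof}
The module of proposition \ref{notfg}, for $n=4$, is the inverse image of $M((X_1,X_2),\alpha)$ under $X_b\mapsto f_b$. It is also $M(f_1,\alpha_1)\otimes_AM(f_2,\alpha_2)$. This excludes 1 and 2.

For 3, choose $f'_1,f'_2\in\F_p[x,y,z,u,v]$ which specialize to $f_1,f_2$ at $z=h$, and let $f'=f'_1f'_2$. The polynomial analogue of $M(\uf',\alpha)$ is holonomic. As usual, one filters it by the spaces of elements with coefficient $a/f'^i$, where $\deg a\leq i(1+\deg f')$.

The series $g=z-h$ has order one. We claim that $M(\uf',\alpha)_g$ is not finitely generated. We use $x,y,u,v,g$ as coordinates and take $B=k[[x,y]]$. We replace $H$ by $\bigoplus_{i,j,l\geq1}Ku^{-i}v^{-j}g^{-l}$ and $\xi$ by $\xi'=u^{-1}v^{-d}g^{-1}$. Since $f'_b\equiv f_b\pmod g$, we have
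$$g^{Q_{i+1}-1}(\uf')^{\mu_i}\,(\xi')^{[Q_{i+1}]}=\delta_i\,\xi' .$$
The proof of proposition \ref{notfg} now applies with $g^{-q_i}\theta_i$ in place of $\theta_i$.
\end{proof}

The corollary says nothing against theories which admit only rational exponents, such as that of \cite{Ly1}.

\begin{corollary}
Suppose that $k$ is complete for a non trivial absolute value. Then there are modules $M(\uf,\alpha)$ which are not finitely generated over the differential operators of the Tate algebra in four variables over $k$. The same holds for the algebra of overconvergent series.
\end{corollary}
\begin{proof}
The coefficients of $f_1,f_2$ lie in $\F_p$, so both series belong to these algebras after a rescaling of the variables. A finite system of generators over either algebra would also generate the module over $A$.
\end{proof}

\section{Accumulation of jumping numbers}

We first read the digits of the exponent $\alpha$ in the opposite direction, as those of a pair of real numbers.

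\begin{theorem}\label{real}
For $A=k[[X_1,\dots,X_n]]$, the two conditions below are equivalent:
\begin{enumerate}
\item[(a)] $n\leq2$.
\item[(b)] For every effective real divisor $\Delta$, the jumping numbers of $t\mapsto\tau(t\Delta)$ have no accumulation point.
\end{enumerate}
Moreover, for $n\geq3$ there are two series with coefficients in $\F_p$ which have infinitely many mixed test ideals with exponents in $[0,1]^2$.
\end{theorem}
\begin{proof}
Suppose that $n\leq2$, and let the $f_i$ be irreducible equations of the components of $\Delta$. By lemma \ref{jac}, $A/J$ has finite length and
$$\uf^{\lfloor\sigma\rfloor}J\subset\tau(\uf^{\sigma})\subset\uf^{\lfloor\sigma\rfloor}A$$
for every $\sigma$. This gives (b).

Now take $\uf$ and $\mu_i$ as in proposition \ref{key}, in four variables. The points $\sigma_i=\sum_{j<i}\mu_j/q_{j+1}$ lie in $[0,1]^2$, and they increase strictly in both coordinates to a limit $\sigma$. We have $q_{i+1}\sigma_{i+1}=Q_{i+1}q_i\sigma_i+\mu_i$. By induction, proposition \ref{key} gives $\uf^{q_i\sigma_i}\xi^{[q_i]}=b_i\xi$, where $b_0=1$ and $b_{i+1}=\delta_ib_i^{Q_{i+1}}$. In other words,
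$$\uf^{q_i\sigma_i}\equiv b_i\,(uv^d)^{q_i-1}\pmod{(u^{q_i},v^{dq_i})}.$$

We set $y=0$ in this congruence, without changing the notation. We can then work in any power series ring whose variables include $x,u,v$. The ideal $\tau_i=\tau(\uf^{\sigma_i})=I_{q_i}(\uf^{q_i\sigma_i})$ is contained in $(x^N,u,v^d)$ if and only if $\ord_xb_i\geq Nq_i$. By (\ref{delta}), each $b_i$ is non zero and
$$\ord_xb_{i+1}\geq\ord_x\delta_i=n_{i+1}Q_{i+1}^2-n_iQ_i\geq Q_{i+1}^2,$$
whereas $q_{i+1}\leq Q_{i+1}^{3/2}$. Thus the largest $N$ with $\tau_i\subset(x^N,u,v^d)$ is finite and tends to infinity with $i$. In particular, infinitely many of the $\tau_i$ are distinct.

Given $t_0<1$, for every large $i$ there are $t,t'\in(t_0,1)$ with $t\sigma\leq\sigma_i\leq t'\sigma$. Hence $t\mapsto\tau(\uf^{t\sigma})$ is not constant on $(t_0,1)$, and its jumping numbers accumulate at $1$.
\end{proof}

If singularities are allowed, neither real coefficients nor formal series are needed. Let $R$ be a normal domain of finite type over $k$, and let $z\in R$ be non zero. An additive map $\phi:R\to R$ is {\em $q^{-1}$-linear} if $\phi(a^qb)=a\phi(b)$; from now on, $q$ is again an arbitrary power of $p$. The (big) test ideal $\tau(R,z^t)$ is the smallest non zero ideal $I$ such that $\phi(z^{\lceil t(q-1)\rceil}I)\subset I$ for all $q$ and all $q^{-1}$-linear $\phi$. Its formation commutes with localization, and it is the unit ideal where $R$ is regular and $z$ is invertible (cf. \cite{Sch}).

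Our example is a family of cones over a rational surface with an anticanonical cycle. Cones were used by Urbinati \cite{Urb} to obtain irrational jumping numbers. The choice of the surface is suggested by work of Ueda \cite{Ued} and Koike \cite{Koi} over $\mathbb{C}$, where a cycle whose normal bundle has degree zero but is not unitary gives a nef divisor which is not semipositive. Lemma \ref{spiral} is a non archimedean estimate in the same spirit.

Let $s$ be an indeterminate. Let $\chi(T)=T^2+T+1$ if $p=2$, and $\chi(T)=T^2-1$ otherwise. Let $\rho$ be the automorphism of $\mathbb{P}^1\times\mathbb{P}^1$ over $k(s)$ which acts on the exponents of the monomials $x^iy^j$ by $\rho(i,j)=(-j,i)$. Let $X$ be the blow-up of the subscheme $\{y=\infty,\ \chi(sx)=0\}$ and of its three other images under the powers of $\rho$. We denote by $E$ the exceptional divisor, and by $C$ the strict transform of the four lines $x,y\in\{0,\infty\}$. The following facts are immediate:
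\begin{itemize}
\item $C$ is a cycle of four rational curves, and $d\log x\wedge d\log y$ has divisor $-C$.
\item On each component of $C$, the divisor $C$ has degree $0$ and $E$ has degree $2$. In particular $C$ is nef. Since $C+E$ is the pull-back of an ample divisor and $C$ meets each exceptional curve, $L=2C+E$ is ample.
\item For $a,l\geq0$, the space $H^0(X,aC+lE)$ is stable under $\rho$. Its elements are Laurent polynomials $G=\sum G_{ij}x^iy^j$ with $|i|,|j|\leq a$, and for $j>l$ the row $\sum_iG_{ij}x^i$ is divisible by $\chi(sx)^{j-l}$.
\end{itemize}

\begin{lemma}\label{corner}
For every $q$ there is a $G\in H^0(X,qC+E)$ with $G_{qq}\neq0$.
\end{lemma}
\begin{proof}
The sheaf $\cO_C(jC+E)$ has degree $2$ on each component, so on each component we may prescribe the values of a section at the two nodes. Hence this sheaf has no $H^1$, and it has a section which is non zero at the node $x=y=\infty$. Starting from $H^1(X,E)=0$, induction gives $H^1(X,jC+E)=0$ for all $j\geq0$. So this section, for $j=q$, lifts to some $G$. Its value at the node is $G_{qq}$.
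\end{proof}

\begin{lemma}\label{spiral}
For every $N\in\N$ there is an $\epsilon\in(0,\frac12]$, independent of $k$, $p$ and $q$, with the following property. If $0\leq l<\epsilon q$ and $G\in H^0(X,2qC+lE)$ has coefficients in $k[s]$, then $\ord_sG_{qq}\geq Nq$.
\end{lemma}
\begin{proof}
Choose $\kappa\geq3$ with $7\kappa/8-1\geq N$. Let $\Gamma$ be the compact set of the $(a,b)\in[-2,2]\times[\frac12,2]$ such that
$$a\geq0,\ \ \kappa(a^3-b^3)\leq a+b\qquad\mbox{or}\qquad a\leq0,\ \ \kappa(b^3-|a|^3)\geq|a|+b .$$
The function $a\mapsto(a+b)/(a^2+ab+b^2)$ is strictly decreasing for $a\geq0$, and its value at $b$ is $2/(3b)$. Put $\beta=2/(3\kappa b)$, so that $\beta\leq b$. Dividing the above inequalities by $a^2+|a|b+b^2$, we see that $-b+\beta\leq a<b+\beta$ on $\Gamma$. By compactness, there is an $\epsilon\in(0,\frac12]$ such that
\begin{equation}\label{width}
(a,b),(a',b)\in\Gamma\quad\Longrightarrow\quad a-a'\leq2b-2\epsilon .
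\end{equation}

Put $\lambda(i,j)=i+\kappa j^3/q^2$ for $j\geq0$. For any $(i,j)\in\Z^2$, let $\Lambda(i,j)$ be the maximum of $\lambda$ over the points of the $\rho$-orbit of $(i,j)$ whose second coordinate is non negative. We may suppose that $G\neq0$, and we set
$$\mu=\min_{i,j}\,\bigl(\ord_sG_{ij}-\Lambda(i,j)\bigr).$$
We claim that $\mu\geq-\kappa q/8-2q$. Since $\Lambda(q,q)\geq q+\kappa q$, this will prove the lemma.

The number $\mu$ does not change when we apply $\rho$ to $G$. So we may suppose that it is attained at a point $(i_0,j)$ with $j\geq0$ and $\Lambda(i_0,j)=\lambda(i_0,j)$. If $j<q/2$, then $\mu\geq-\lambda(i_0,j)$ gives the claim.

Suppose that $j\geq q/2$, and let $c=\mu+\kappa j^3/q^2$. For every $i$ we have $\ord_sG_{ij}-i\geq c$. Equality holds for $i=i_0$, and it can hold only if $\Lambda(i,j)=\lambda(i,j)$. In that case, comparing $(i,j)$ with $(-j,i)$ if $i\geq0$ and with $(j,-i)$ if $i\leq0$, we find $(i/q,j/q)\in\Gamma$.

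Now write $s^{-c}\sum_iG_{ij}x^i$ as a Laurent polynomial in $T=sx$. Its coefficients lie in $k[s]_{(s)}$. By Gauss's lemma, its reduction modulo $s$ is a non zero multiple of $\chi(T)^{j-l}$. The extreme exponents of this reduction differ by at least $2(j-l)>2j-2\epsilon q$, and both are cases of equality. This contradicts (\ref{width}).
\end{proof}

Let $S=k[s,x^{\pm1},y^{\pm1},z^{\pm1}]$ and $R'=\bigoplus_{l\geq0}H^0(X,lL)z^l$. The ring $R'$ is normal and finitely generated over $k(s)$. Choose a finite set of generators which lies in $S$ and contains $z$, $x^{\pm1}z$ and $y^{\pm1}z$. Let $R$ be the normalization of the $k[s]$-algebra which they generate. Then $R$ is a normal domain of dimension $4$ and of finite type over $k$, with
$$R_z=S,\qquad R\otimes_{k[s]}k(s)=R' .$$

\begin{theorem}\label{normal}
The jumping numbers of $t\mapsto\tau(R,z^t)$ accumulate at $1$.
\end{theorem}
\begin{proof}
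Let $\Psi_q$ be the iterated Cartier operator of $S$, written in the basis $\omega=ds\wedge d\log x\wedge d\log y\wedge d\log z$. It is the $q^{-1}$-linear map given by
$$\Psi_q(s^ax^iy^jz^l)=s^{(a+1)/q-1}x^{i/q}y^{j/q}z^{l/q}$$
when these exponents are integers, and by zero otherwise. Every $q^{-1}$-linear map of $S$ has the form $\Psi_q(W\cdot)$ with $W=\sum W_lz^l\in S$.

Let $Y$ be the complement of the vertex in $\Spec(R')$. It is a $\mathbb{G}_m$-bundle over $X$, and the divisor of $\omega$ on $Y$ is the pull-back of $-C$. By duality for the Frobenius morphism (cf. \cite{BK}, \S1.3), $\Psi_q(W\cdot)$ preserves $\cO_Y$ if and only if $W\omega^{1-q}$ is regular on $Y$. This means that
\begin{equation}\label{hom}
W_l\in H^0(X,(q-1)C+lL)\qquad\mbox{for all }l .
\end{equation}
Thus every $q^{-1}$-linear map of $R$ satisfies (\ref{hom}). Conversely, a map satisfying (\ref{hom}) preserves $R'$, so its product with some non zero element of $k[s]$ preserves $R$.

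Let $\fb_t\subset k[s]$ be the ideal formed by the coefficients of $xyz$ in the elements of $\tau(R,z^t)$. It is enough to show that $\fb_t\neq0$ for all $t<1$, and that for every $N$ we have $\fb_t\subset(s^N)$ when $t<1$ is close to $1$.

Let $t<1$. Since $R_z$ is regular, $\tau(R,z^t)$ contains a power of $z$. For $q\gg0$, it therefore contains $\phi(z^{q-1})$ for every $q^{-1}$-linear map $\phi$ of $R$. Take $G$ as in lemma \ref{corner}. After multiplying it by a suitable polynomial in $s$, we may suppose that $G\in S$ and $\Psi_q(G_{qq})\neq0$. Then $W=Gz$ satisfies (\ref{hom}), and the coefficient of $xyz$ in $\Psi_q(Wz^{q-1})$ is $\Psi_q(G_{qq})$. Hence $\fb_t\neq0$.

Given $N$, take $\epsilon$ as in lemma \ref{spiral}, and let $1-\epsilon/2<t<1$. Let $I$ be the additive group generated by the elements $\phi(z^{\lceil t(q-1)\rceil})$, for all $q>2/\epsilon$ and all $q^{-1}$-linear maps $\phi$ of $R$. It is a non zero ideal. It has the stability property which defines the test ideal, because
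$$\lceil t(q-1)\rceil+q\lceil t(q'-1)\rceil\geq\lceil t(qq'-1)\rceil .$$
So $\tau(R,z^t)\subset I$. For $\phi=\Psi_q(W\cdot)$, the coefficient of $xyz$ in $\phi(z^{\lceil t(q-1)\rceil})$ is $\Psi_q(G_{qq})$, where $G=W_l$ and $l=q-\lceil t(q-1)\rceil$. We have $0<l<\epsilon q$, and (\ref{hom}) gives $G\in H^0(X,2qC+lE)$. By lemma \ref{spiral}, $s^{Nq}$ divides $G_{qq}$, and so $s^N$ divides $\Psi_q(G_{qq})$. Hence $\fb_t\subset(s^N)$.
\end{proof}

\begin{corollary}\label{zero}
Let $R$ be constructed as above over $k=\mathbb{C}$, and let $\cJ(R,z^t)$ be the multiplier ideal of de Fernex and Hacon. Then the jumping numbers of $t\mapsto\cJ(R,z^t)$ accumulate at $1$.
\end{corollary}
\begin{proof}
We consider rational values $t<1$, and we define $\fb_t$ as before, using $\cJ$ in place of $\tau$. By \cite{dFH}, the formation of $\cJ(R,z^t)$ is local. Moreover, it is the largest of the usual multiplier ideals $\cJ(\Theta+t\dv z)$, where $\Theta\geq0$ and $K_R+\Theta$ is $\Q$-Cartier.

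By \cite{Taka}, a general reduction of $\cJ(\Theta+t\dv z)$ to positive characteristic is the test ideal of the reduced pair. It is thus contained in the test ideal of $z^t$. The last paragraph of the preceding proof uses only the equality $R_z=S$ and the open immersion of $Y$ into the generic fibre, and both persist in a general reduction. Since $\epsilon$ is independent of $p$, we obtain $\fb_t\subset(s^N)$ for $t>1-\epsilon/2$.

To see that $\fb_t\neq0$, take a rational number $\eta$ with $0<\eta<1-t$. Let $Z$ be a general member of $|e(C+\eta L)|$, with $e$ large and divisible. Over a dense open subset of the $s$-line, the cone $\Theta$ over $Z/e$ makes $K_R+\Theta$ a $\Q$-Cartier divisor, since $K_X+Z/e\sim_{\Q}\eta L$. The total space of $L^{-1}$ is a log resolution, and its zero section has log discrepancy $-\eta$ with respect to $\Theta$. Along the zero section, $C$ and $E$, the function $z$ has orders $1,2,1$, and $xyz$ has orders at least $1,1,0$. The inequalities $1-\eta>t$, $2>2t$ and $1>t$ show that $xyz\in\cJ(\Theta+t\dv z)$ over that open subset. Hence $\fb_t\neq0$.
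\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} J.-P. Allouche and J. Shallit. The ring of $k$-regular sequences. {\em Theoret. Comput. Sci.} 98 (1992).

\bibitem{ABL} J. \`Alvarez Montaner, M. Blickle and G. Lyubeznik. Generators of $D$-modules in positive characteristic. {\em Math. Res. Lett.} 12 (2005).

\bibitem{Bav} V. V. Bavula. Dimension, multiplicity, holonomic modules, and an analogue of the inequality of Bernstein for rings of differential operators in prime characteristic. {\em Represent. Theory} 13 (2009).

\bibitem{Ber} I. N. Bernstein. The analytic continuation of generalized functions with respect to a parameter. {\em Funct. Anal. Appl.} 6 (1972).

\bibitem{Bit} T. Bitoun. On a theory of the $b$-function in positive characteristic. {\em Selecta Math.} 24 (2018).

\bibitem{Bj} J.-E. Bj\"ork. {\em Rings of Differential Operators}. North-Holland, 1979.

\bibitem{BMS1} M. Blickle, M. Musta\c{t}\u{a} and K. E. Smith. Discreteness and rationality of $F$-thresholds. {\em Michigan Math. J.} 57 (2008).

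\bibitem{BMS2} M. Blickle, M. Musta\c{t}\u{a} and K. E. Smith. $F$-thresholds of hypersurfaces. {\em Trans. Amer. Math. Soc.} 361 (2009).

\bibitem{BSTZ} M. Blickle, K. Schwede, S. Takagi and W. Zhang. Discreteness and rationality of $F$-jumping numbers on singular varieties. {\em Math. Ann.} 347 (2010).

\bibitem{Bog} R. B\o gvad. An analogue of holonomic $D$-modules on smooth varieties in positive characteristics. {\em Homology Homotopy Appl.} 4 (2002).

\bibitem{BK} M. Brion and S. Kumar. {\em Frobenius Splitting Methods in Geometry and Representation Theory}. Birkh\"auser, 2005.

\bibitem{dFH} T. de Fernex and C. D. Hacon. Singularities on normal varieties. {\em Compos. Math.} 145 (2009).

\bibitem{FN} M. Fern\'andez-Lebr\'on and L. Narv\'aez-Macarro. Conservation of the noetherianity by perfect transcendental field extensions. {\em Rev. Mat. Iberoamericana} 19 (2003).

\bibitem{GS} P. Graf and K. Schwede. Discreteness of $F$-jumping numbers at isolated non-$\Q$-Gorenstein points. {\em Proc. Amer. Math. Soc.} 146 (2018).

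\bibitem{JNQ} J. Jeffries, L. N\'u\~nez-Betancourt and E. Quinlan-Gallego. Bernstein--Sato theory for singular rings in positive characteristic. {\em Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{Koi} T. Koike. Ueda theory for compact curves with nodes. arXiv:1507.00109.

\bibitem{Ly1} G. Lyubeznik. $F$-modules: applications to local cohomology and $D$-modules in characteristic $p>0$. {\em J. Reine Angew. Math.} 491 (1997).

\bibitem{Ly2} G. Lyubeznik. A characteristic-free proof of a basic result on $\cD$-modules. {\em J. Pure Appl. Algebra} 215 (2011).

\bibitem{MN} Z. Mebkhout and L. Narv\'aez-Macarro. La th\'eorie du polyn\^ome de Bernstein--Sato pour les alg\`ebres de Tate et de Dwork--Monsky--Washnitzer. {\em Ann. Sci. \'Ecole Norm. Sup.} 24 (1991).

\bibitem{Mus} M. Musta\c{t}\u{a}. Bernstein--Sato polynomials in positive characteristic. {\em J. Algebra} 321 (2009).

\bibitem{Nar} L. Narv\'aez-Macarro. A note on the behaviour under a ground field extension of quasi-coefficient fields. {\em J. London Math. Soc.} 43 (1991).

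\bibitem{Per} F. P\'erez. On the constancy regions for mixed test ideals. {\em J. Algebra} 396 (2013).

\bibitem{Sch} K. Schwede. Test ideals in non-$\Q$-Gorenstein rings. {\em Trans. Amer. Math. Soc.} 363 (2011).

\bibitem{Taka} S. Takagi. An interpretation of multiplier ideals via tight closure. {\em J. Algebraic Geom.} 13 (2004).

\bibitem{Take} D. Takeuchi. Bernstein--Sato theory for $D$-modules in positive characteristic. arXiv:2604.14584.

\bibitem{Ued} T. Ueda. Neighborhood of a rational curve with a node. {\em Publ. Res. Inst. Math. Sci.} 27 (1991).

\bibitem{Urb} S. Urbinati. Discrepancies of non-$\Q$-Gorenstein varieties. {\em Michigan Math. J.} 61 (2012).

\end{thebibliography}

\end{document}
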